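\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[centering]{geometry}
\usepackage{amssymb,mathtools,hyperref}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}

\title[A phase transition for the planar $H^{2|2}$ model]{Weak Localization and a Sharp Phase Transition for the $H^{2|2}$ Model with Inverse Quartic Weights in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $H^{2|2}$-model and the Vertex Reinforced Jump Process on $\Z^2$ with weights asymptotic to $\lambda|x-y|^{-4}$, the Euclidean counterpart of the critical Dyson hierarchical lattice. We prove that there is a phase transition, with sharp threshold $\lambda=1/\pi^2$.

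Below the threshold, however strong the short-range weights are, the process moves on the scale $\sqrt t$ and the continuous space scaling limits of the model are non-deterministic measures. Above it, for strong nearest neighbor weights, the scaling limit is the Lebesgue measure. The position at an exponential time then obeys a central limit theorem on the scale $\sqrt{t\log t}$, with variance $\frac\pi2(\lambda-\pi^{-2})$. The proof establishes the one-loop renormalization group equation on all scales.
\end{abstract}

\maketitle

\section{Introduction}
The scaling theory of localization describes a disordered conductor by one running coupling, its conductance. In two dimensions this coupling is marginal. Its fate is decided by weak localization, a universal loss of conductance at each doubling of the length scale, which is the one-loop effect in a non-linear sigma model~\cite{Pol}. The $H^{2|2}$-model~\cite{Zir,DSZ} is a natural place to test this picture, since its effective field is the random environment of the Vertex Reinforced Jump Process (VRJP)~\cite{ST}.

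Huang, Wang and Zeng~\cite{HWZ}, building on~\cite{DMR1}, studied the model on the Dyson hierarchical lattice of spectral dimension two. There the coupling does not run at all, and they obtain a random measure as scaling limit at every temperature. On $\Z^2$ with nearest neighbor weights, in contrast, Wang and Zeng~\cite{WZ} recently proved exponential localization at every temperature. The hierarchical weights decay like the inverse square of the volume, so their direct planar counterpart is
\begin{equation}\label{eq:model}
W_{xy}=J(x-y)+\kappa\one_{\{|x-y|=1\}},\qquad \lim_{|x|\to\infty}|x|^4J(x)=\lambda\in(0,\infty).
\end{equation}
Here $\kappa\ge0$, and $J$ is positive on $\Z^2\setminus\{0\}$ and invariant under the symmetries of the square. This is a borderline case: an extra factor $(\log|x|)^\alpha$ with $\alpha>1$ makes the VRJP transient~\cite{DMR2}.

The weights~\eqref{eq:model} also arise for quantum dipoles in the plane. Using a supermatrix sigma model, Aleiner, Altshuler and Efetov~\cite{AAE} predicted two behaviors for such systems: critical diffusion with a scale-independent diffusion constant, and a metal whose diffusion constant grows logarithmically (see also~\cite{DKB}). We prove that the $H^{2|2}$-model has both phases, and we compute the threshold.

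\medskip
\noindent{\bf Theorem (Informal).} Let $X$ be the VRJP with weights~\eqref{eq:model}, and let $T$ be an independent exponential time whose mean tends to infinity.
\begin{itemize}
\item If $\lambda<1/\pi^2$, then for every $\kappa$ the family $X_T/\sqrt T$ is tight and non-degenerate, and every scaling limit of the effective field is a non-deterministic measure.
\item If $\lambda=1/\pi^2$, then $X_T/\sqrt{T\log T}\to0$ for every $\kappa$.
\item If $\lambda>1/\pi^2$ and $\kappa$ is large, then the scaling limit is the Lebesgue measure, and
\[
\frac{X_T}{\sqrt{T\log T}}\Longrightarrow\mathcal N\Big(0,\frac\pi2\Big(\lambda-\frac1{\pi^2}\Big)\mathrm{Id}\Big).
\]
\end{itemize}
\medskip

The precise statements are Theorems~\ref{th:walk} and~\ref{th:measure}. The Markov walk with rates~\eqref{eq:model} satisfies the last display for every $\lambda$, with variance $\frac\pi2\lambda$, and independent elliptic disorder does not change its scaling~\cite{BD}. Reinforcement thus subtracts exactly $1/\pi^2$ from $\lambda$, whatever the microscopic details. The threshold is sharp in the same sense as the value $\beta=1$ for inverse square percolation on $\Z$~\cite{AN,IN}.

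The heart of the paper is Theorem~\ref{th:flow}. It says that the conductance $g$ at pinning strength $h$, as long as it stays large, satisfies
\[
\frac{dg}{d\log(1/h)}=\frac{\pi\lambda}4-\frac1{4\pi}+o(1).
\]
Scale-by-scale analyses of diffusion in a prescribed log-correlated potential rest on quantitative homogenization and on independence between scales~\cite{ABK}. Our environment has no such independence. Instead we view the trajectory of the VRJP as an observation of its environment. After a change of gauge, the posterior mean of the Green function decreases along the trajectory as a quadratic form. This bounds how much the past can influence the future, and it requires no control of rare bad regions.

Section~\ref{sec:general} collects martingale and monotonicity properties on arbitrary finite graphs. Section~\ref{sec:plane} proves the renormalization group equation. Section~\ref{sec:limit} deduces the scaling limits.

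\section{Martingale and monotonicity properties of the $H^{2|2}$-model}\label{sec:general}

\subsection{The random Schr\"odinger operator and its one-site law}
Let $V$ be finite, and let $W$ be a symmetric matrix with non-negative entries and zero diagonal. Put $H=2\operatorname{diag}(\beta)-W$ and $G=H^{-1}$. For $\theta\in(0,\infty)^V$ and $\eta\in[0,\infty)^V$,
\begin{equation}\label{eq:law}
d\nu^{W,\theta,\eta}=\Big(\frac2\pi\Big)^{|V|/2}\one_{\{H>0\}}\,e^{-\frac12\langle\theta,H\theta\rangle-\frac12\langle\eta,G\eta\rangle+\langle\theta,\eta\rangle}\frac{\prod_x\theta_x}{\sqrt{\det H}}\,d\beta
\end{equation}
is a probability measure~\cite{STZ,LW,SZ}. This is the only result about the model that our proofs use. We write $\E^\theta$ for its expectation, and omit $\theta$ when $\theta=1$.

We take $\eta>0$. The entries of $G$ are non-negative, so $\psi=G\eta$ is positive. Under $\E$ one has $\psi=e^u$, where $u$ is the effective field of the $H^{2|2}$-model with pinning $\eta$. For functions $\mu,\rho$ on $V$ set
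\[
G(\mu,\rho)=\langle\mu,G\rho\rangle,\qquad K^\theta=\E^\theta G,\qquad F^\mu=G\mu/\psi .
\]
Note that $|F^\mu|\le\max|\mu/\eta|$. If $0\le\rho\le\eta$ then $G(\rho,\rho)\le\langle\rho,\psi\rangle$, so the normalization of $\nu^{W,\theta,\eta-\rho}$ gives
\begin{equation}\label{eq:exp}
\E^\theta e^{\langle\rho,\psi\rangle/2}\le e^{\langle\rho,\theta\rangle}.
\end{equation}
In particular all moments of $\psi$ and $G$ grow at most polynomially in $\theta$.

Call a random variable \emph{$x$-free} if it is a function of $(\beta_y)_{y\ne x}$. By the Schur complement formula, the variables $F^\mu_x$, $\hat\eta_x=\psi_x/G(x,x)$ and $G(\mu,\rho)-\hat\eta_x\psi_xF^\mu_xF^\rho_x$ are $x$-free. Given $(\beta_y)_{y\neq x}$, the variable $\gamma=1/G(x,x)$ has density proportional to $\gamma^{-1/2}e^{-(\theta_x^2\gamma+\hat\eta_x^2/\gamma)/2}$. Hence $\psi_x$ is conditionally inverse Gaussian, with mean $\theta_x$ and variance $\theta_x/\hat\eta_x$. For bounded $x$-free $\Phi$ we obtain
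\begin{equation}\label{eq:onesite}
\E^\theta[\psi_x\Phi]=\theta_x\E^\theta\Phi,\qquad
\E^\theta[(\psi_x-\theta_x)\,\Phi\, G(\mu,\rho)]=\theta_x\E^\theta[\Phi F^\mu_xF^\rho_x].
\end{equation}
Taking $\rho=\eta$ shows that $K$ is the covariance matrix of $\psi$. We define
\begin{gather*}
f^\mu(x,\theta)=\E^\theta F^\mu_x=K^\theta(\delta_x,\mu)/\theta_x,\qquad B^{\mu\rho}(x,\theta)=\E^\theta[F^\mu_xF^\rho_x],\\
\Gamma^\theta_x(\mu,\rho)=\E^\theta\Big[\eta_xF^\mu_xF^\rho_x+\sum_yW_{xy}\psi_y(F^\mu_x-F^\mu_y)(F^\rho_x-F^\rho_y)\Big].
\end{gather*}
The bilinear form $\Gamma^\theta_x$ is positive semi-definite.

\subsection{Martingales along the VRJP}
The VRJP jumps from $x$ to $y$ at rate $W_{xy}L_t(y)$, where $L_t(y)=1+\int_0^t\one_{\{X_s=y\}}ds$. Let $T$ be the first ring of a clock with rate $\eta_{X_t}$. The process continues after $T$. We write $E_a$ for expectation when $X_0=a$, and $\cF_t$ for the filtration of the process and the clock. We abbreviate $f^\mu_t=f^\mu(X_t,L_t)$, similarly $B_t$ and $\Gamma_t$, and put $\ell(\mu)=\int_0^T\mu(X_t)\,dt$.

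Identity~\eqref{eq:dynkin} below is a form of the isomorphism theorem of Bauerschmidt, Helmuth and Swan~\cite{BHS}, and we follow their generator argument.

\begin{prop}\label{pr:mart}
If $|\Phi|$ is bounded by a polynomial in $\psi$, then
\begin{equation}\label{eq:dynkin}
\E[\Phi\,G(\delta_a,\mu)]=E_a\int_0^T\mu(X_t)\,\E^{L_t}[\Phi]\,dt.
\end{equation}
The processes
\begin{equation}\label{eq:marts}
\one_{\{t<T\}}f^\mu_t+\int_0^{t\wedge T}\mu(X_s)\,ds\qquad\text{and}\qquad K^{L_{t\wedge T}}(\mu,\rho)+\one_{\{t<T\}}B^{\mu\rho}_t
\end{equation}
are martingales, bounded in every $L^p$. Moreover
\begin{align}
\partial_{\theta_x}K^\theta(\mu,\rho)&=\mu_xf^\rho(x,\theta)+\rho_xf^\mu(x,\theta)-\Gamma^\theta_x(\mu,\rho),\label{eq:dK}\\
\partial_{\theta_x}\big[K^\theta(\mu/\theta,\rho/\theta)\big]&=-\Gamma^\theta_x(\mu/\theta,\rho/\theta).\label{eq:gauge}
\end{align}
\end{prop}

\begin{proof}
The generator of $(X,L)$ killed at $T$ is
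\[
\mathcal Au(x,\theta)=\partial_{\theta_x}u(x,\theta)+\sum_yW_{xy}\theta_y\big(u(y,\theta)-u(x,\theta)\big)-\eta_xu(x,\theta).
\]
Let $U$ be a random vector such that $U$ and $HU$ are bounded by polynomials in $\psi$, and let $u(x,\theta)=\E^\theta[U_x]/\theta_x$. The logarithmic derivative of~\eqref{eq:law} in $\theta_x$ is $1/\theta_x-(H\theta)_x+\eta_x$. Substituting gives
\[
\mathcal Au(x,\theta)=-\E^\theta[(HU)_x].
\]
All these functions grow polynomially in $\theta$ and $T$ has an exponential tail, so Dynkin's formula applies.

The choice $U=\Phi\,G\mu$ gives~\eqref{eq:dynkin} and the first martingale. For $U=G(\mu,\rho)\psi$ we have $u=K^\theta(\mu,\rho)+B^{\mu\rho}$ by~\eqref{eq:onesite}, and $HU=G(\mu,\rho)\eta$. This gives the second martingale.

For $U=(G(\mu,\rho)-F^\mu F^\rho)\psi$ we have $u=K^\theta(\mu,\rho)$, whence $\partial_{\theta_x}K^\theta(\mu,\rho)=\E^\theta[H(\psi F^\mu F^\rho)_x]$. Now $H(\psi w)_x=\eta_xw_x+\sum_yW_{xy}\psi_y(w_x-w_y)$ for any $w$, and $H(\psi F^\mu)=\mu$. The product rule gives~\eqref{eq:dK}, and the chain rule gives~\eqref{eq:gauge}.
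\end{proof}

\subsection{The derivative in an edge weight}
The following is an explicit version, for quadratic forms with signed coefficients, of Poudevigne's monotonicity~\cite{Pou}. Derivatives in the weights also drive the argument of~\cite{WZ}.

\begin{prop}\label{pr:edge}
For $x\ne y$ we have $\partial_{W_{xy}}K(\mu,\mu)=-\E[\psi_y(F^\mu_x-F^\mu_y)^2]$. In particular $K$ decreases as a quadratic form when the weights increase.
\end{prop}

\begin{proof}
Write $K=K(\mu,\mu)$ and drop the superscript $\mu$. Apply the generator with perturbed weight to the unperturbed function $f$. This gives
\[
\partial_{W_{xy}}K=\sum_a\mu_aE_a\int_0^T\one_{\{X_t=x\}}L_t(y)\big(f(y,L_t)-f(x,L_t)\big)dt+(x\leftrightarrow y).
\]
By~\eqref{eq:dynkin}, each of the two terms with a plus sign equals $\E[\psi_xF_x\psi_yF_y]$. In the other two terms, $f_t$ is the conditional mean of $\int_t^T\mu(X_s)ds$. Since $K=\sum_a\mu_aE_a\int_0^\infty\mu(X_t)e^{-\langle\eta,L_t-1\rangle}dt$, Fubini's theorem yields
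\[
\partial_{W_{xy}}K=2\E[\psi_xF_x\psi_yF_y]+(\partial_{\eta_x}+\partial_{\eta_y}-\partial_{\eta_x}\partial_{\eta_y})K.
\]
The logarithmic derivative of~\eqref{eq:law} in $\eta_x$ is $1-\psi_x$, and $\partial_{\eta_y}F_x=-F_xF^{\delta_y}_x$. With~\eqref{eq:onesite} we get
\begin{gather*}
\partial_{\eta_x}K=-\E F_x^2,\qquad \partial_{\eta_y}K=-\E[\psi_yF_y^2],\qquad\partial_{\eta_x}\partial_{\eta_y}K=\E[F_x^2(\psi_y-1+2F_x^{\delta_y})],\\
\E[\psi_xF_x\psi_yF_y]=\E[\psi_yF_xF_y+F_x^2F_x^{\delta_y}].
\end{gather*}
Substituting these four identities proves the formula.
\end{proof}

\section{The $H^{2|2}$-model on $\Z^2$ with inverse quartic weights}\label{sec:plane}

\subsection{Setting and exact identities}
From now on $\eta=h$ is constant, so $T$ is an independent exponential time with mean $1/h$. The weights $W_{xy}=W(x-y)$ have the symmetries of the square. We write $E=E_0$, and $\|\cdot\|_p$ for $L^p$ norms with respect to the VRJP.

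Section~\ref{sec:general} is applied on a torus of side $\mathsf L$, identified with a centered box, after deleting the edges longer than $\mathsf L/3$. In this section the weights have finite range and $h$ is bounded below. The jump rate at time $t$ is $O(1+t)$, so the distance traveled before $T$ has a stretched exponential tail, uniformly in $\mathsf L$. Wrapping around the torus, and replacing Fourier sums by integrals, therefore cause errors that vanish as $\mathsf L\to\infty$. We take $\mathsf L$ large after all other parameters, and suppress these errors. Integrals over $k\in[-\pi,\pi]^2$ use the normalized measure.

Let $T'$ be an independent copy of $T$, and put
\[
Y=X_T,\qquad Y'=X_{T+T'}-X_T,\qquad\varphi(k)=E\cos(k\cdot Y),\qquad g=\tfrac h4E|Y|^2.
\]
We call $g$ the \emph{conductance}. By~\eqref{eq:dynkin}, the law of $Y$ is $hK(0,\cdot)$. In particular $\varphi\ge0$, and by Proposition~\ref{pr:edge}, $\varphi$ decreases when the weights increase. We often use that $hE\int_0^T\Psi(X_t,L_t)\,dt=E\Psi(Y,L_T)$ for any function $\Psi$.

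Consider the Markov kernel $P(x,y)=hG(x,y)/\psi_x$, whose row $x$ is $x$-free. Given $\beta$, let $Z_x,Z'_x$ be independent samples from $P(x,\cdot)$, and let $\chi_x$ be the conditional mean of $Z_x-x$. By~\eqref{eq:marts}, $hf^\mu_T=E[\mu(Y+Y')\mid\cF_T]$. So by~\eqref{eq:dynkin} and~\eqref{eq:onesite}, the probability that $Y=z$ and $Y+Y'=w$ is $h\E[G(0,z)P(z,w)]=\E[P(z,0)P(z,w)]$. Thus
\begin{equation}\label{eq:twostep}
(Y,Y')\overset d=(-Z_0,Z_0').
\end{equation}
Differentiating the exponential density gives, for any $\phi$,
\begin{equation}\label{eq:hflow}
-h\partial_hE\phi(Y)=E\phi(Y+Y')-E\phi(Y),\qquad\text{and hence}\qquad -h\partial_hg=-\tfrac h2\,\E|\chi_0|^2.
\end{equation}
Next, for $\rho\geq0$, the quantity $E_a[\one_{\{Y=z\}}e^{-\ell(\rho)}]$ is $h$ times the entry $K(a,z)$ for the pinning $h+\rho$. It is therefore symmetric in $a$ and $z$, which gives the reversal identity
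\begin{equation}\label{eq:reverse}
(Y,L_T)\overset d=(-Y,L_T(Y+\cdot)).
\end{equation}

\begin{prop}[Adding long edges]\label{pr:long}
Let $\partial_j$ be the derivative in a symmetric direction $j$ with $0\le j(y)\le C_0|y|^{-4}\one_{\{|y|>R\}}$, where $hR^2\ge1$. For $\phi(x)$ equal to $|x|^2$, $|x|^8$ or $1-\cos(k\cdot x)$,
\[
|\partial_jE\phi(Y)|\le\frac Ch\sum_yj(y)\phi(y)+\frac C{hR^2}E\phi(Y).
\]
Moreover $\big|(4\partial_jg)^{1/2}-(\sum_yj(y)|y|^2)^{1/2}\big|\le C\|Y\|_2/R$. The constant $C$ depends only on $C_0$.
\end{prop}

\begin{proof}
Polarizing Proposition~\ref{pr:edge} and using translation invariance,
\[
\partial_jE\phi(Y)=\frac1{2h}\sum_yj(y)\,\E\big[\psi_0\big(2\phi(Z_0-Z_y)-\phi(Z_0-Z_0')-\phi(Z_y-Z_y')\big)\big].
\]
In particular $4\partial_jg=\sum_yj(y)\E[\psi_0|y+\chi_y-\chi_0|^2]$. Each $\phi$ satisfies $\phi(x+y)\le C\phi(x)+C\phi(y)$, and $\E[\psi_0\phi(Z_0)]=E\phi(Y)$. By~\eqref{eq:onesite} at $y$ and then~\eqref{eq:dynkin},
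\[
\E[\psi_0\phi(Z_y-y)]\le\E[\psi_0\psi_y\phi(Z_y-y)]=E[L_T(-y)\phi(Y)].
\]
Summing against $j$ gives at most $CE[(R^{-2}+TR^{-4})\phi(Y)]\le CR^{-2}E\phi(Y)$, because $hE[T\phi(Y)]=E\phi(Y+Y')\le CE\phi(Y)$. The first claim follows. The second follows from the same bounds and Minkowski's inequality.
\end{proof}

\subsection{The influence of the past}
For $r\in\{1,3,9,\dots\}$, let $b_r$ be the uniform probability on the centered box of side $r$, and put
\[
v_r=K(b_r,b_r),\qquad q_r=\sup_aE_a[\ell(b_r)^2].
\]
Since $hK$ is a Markov kernel, $v_r\le1/(hr^2)$. Since $K$ has non-negative entries, $v_{r/A}\le A^2v_r$.

In this subsection we assume that $W(x)\ge c_0|x|^{-4}$ on the boxes that appear. Then $b_r(x)\le C(r-1)^2W(x)$ for $x\ne0$.

\begin{prop}\label{pr:past}
For every $\mu$ and every $p\ge2$,
\[
\big\|hf^\mu_T-h(b_r*K\mu)(Y)\big\|_p\le C_p\Big(v_r^{1/2}+\big(h(r-1)^2\big)^{1/p}\Big)\|\mu(Y)\|_p .
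\]
\end{prop}

\begin{proof}
The martingale $N_t=E[\mu(Y)\mid\cF_t]$ equals $hf^\mu_t$ before $T$. By Burkholder's inequality, the sum of the $p$-th powers of the absolute values of its jumps has mean at most $C_pE|\mu(Y)|^p$. Compensating this sum gives
\begin{equation}\label{eq:jumps}
E\sum_yb_r(y-Y)L_T(y)\,|hf^\mu(y,L_T)-hf^\mu_T|^p\le C_p\,h(r-1)^2E|\mu(Y)|^p.
\end{equation}
We may therefore replace $f^\mu_T$ by its average over the box around $Y$.

For any translate $b$ of $b_r$, the average of $f^\mu(\cdot,\theta)$ against $b$ is $K^\theta(b/\theta,\mu)$. Since $F^1=1/h$, we have $\Gamma^\theta_x(\rho,1)=f^\rho(x,\theta)$. So~\eqref{eq:dK} gives
\[
\partial_{\theta_x}\big[K^\theta(b/\theta,\mu)\big]=-\Gamma^\theta_x(b/\theta,\mu-\mu_x).
\]
By~\eqref{eq:gauge}, $\int_0^T\Gamma_t(b/L_t,b/L_t)\,dt\le v_r$. The Cauchy--Schwarz inequality now yields, simultaneously for all translates $b$,
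\[
|K^{L_T}(b/L_T,\mu)-K(b,\mu)|^2\le v_r\,\mathcal E_\infty,\qquad \mathcal E_t=\int_0^{t\wedge T}\Gamma_s\big(\mu-\mu(X_s),\mu-\mu(X_s)\big)ds.
\]
By~\eqref{eq:dK}, $d\mathcal E_t=h^{-1}\mu(X_t)^2dt-dK^{L_t}(\mu,\mu)$ before $T$. Since $B^{\mu\mu}\ge0$, the second martingale in~\eqref{eq:marts} shows that $E[\mathcal E_\infty-\mathcal E_t\mid\cF_t]\le h^{-2}E[\mu(Y)^2\mid\cF_t]$. The Garsia--Neveu lemma~\cite[Chapter~VI]{DM} then gives
\begin{equation}\label{eq:garsia}
\|h^2\mathcal E_\infty\|_{p/2}\le\tfrac p2\|\mu(Y)\|_p^2 ,
\end{equation}
which completes the proof.
\end{proof}

For $\mu=b_r$ a better estimate is available.

\begin{prop}\label{pr:occ}
If $v_{r'}\le1/32$, then $q_r\le C\big(v_rv_{r'}+(r'-1)^4/r^4\big)$. For all $r,r'$ and every starting point,
\[
\big\|f^{b_r}_T-(b_{r'}*Kb_r)(Y)\big\|_2^2\le C\Big(v_{r'}\big(\sqrt{v_rq_r}+q_r\big)+h(r'-1)^2q_r\Big).
\]
\end{prop}

\begin{proof}
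Write $b=b_r$, $v=v_r$, $v'=v_{r'}$ and $q=E_a\ell(b)^2$. Put $I=2\int_0^Tb(X_t)f^b_t\,dt$, so that $E_aI=q$. Let $\bar f_t$ be the average of $f^b(\cdot,L_t)$ over the box of side $r'$ around $X_t$. As in~\eqref{eq:jumps}, the jumps of the first martingale in~\eqref{eq:marts} give
\begin{equation}\label{eq:jumps2}
E_a\int_0^T|f^b_t-\bar f_t|^2dt\le C(r'-1)^2q.
\end{equation}
By~\eqref{eq:dK}, $K^{L_t}(b,b)\le v+I$ for $t\le T$. Hence $\bar f_t^{\,2}\le v'(v+I)$ by~\eqref{eq:gauge} and Cauchy--Schwarz. Using also $b\le r^{-2}$, we get
\[
q=E_aI\le2\sqrt{q\,v'(v+q)}+C\,\frac{r'-1}r\,q^{3/4}.
\]
This implies the first claim.

For the second claim, \eqref{eq:jumps2} allows us to replace $f^b_T$ by $\bar f_T$. Let $\sigma_t=b-b/L_t$, so that $0\le\sigma_t\le b$. By~\eqref{eq:dK} and the chain rule,
\[
\tfrac d{dt}K^{L_t}(\sigma_t,\sigma_t)\le2b(X_t)f_t^{\sigma_t}\le2b(X_t)f^b_t .
\]
Thus $K^{L_T}(\sigma_T,\sigma_T)\le I$. The form $K-K^{L_T}(\cdot/L_T,\cdot/L_T)$ lies between $0$ and $K$ by~\eqref{eq:gauge}. Let $\vartheta$ be its value at $(b,b)$. Splitting $b=b/L_T+\sigma_T$, we obtain for every translate $b'$ of $b_{r'}$
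\[
|K^{L_T}(b'/L_T,b)-K(b',b)|\le\sqrt{v'\vartheta}+\sqrt{v'I}.
\]
Finally $K^{L_T}(b,b)\le(\sqrt{v-\vartheta}+\sqrt I)^2$, while $E_aK^{L_T}(b,b)\ge v$ by~\eqref{eq:marts}. Therefore $E_a\vartheta\le2\sqrt{vq}+q$.
\end{proof}

\subsection{The renormalization flow}
Let $J$ have the symmetries of the square, with $c_0\le|x|^4J(x)\le C_0$, and fix $a\ge0$. For $s\ge0$ put
\[
h=\kappa^{3/4}e^{-s},\qquad Q=\kappa+as,\qquad\xi=\sqrt{Q/h},\qquad R=Q^{1/20}\xi .
\]
Here $Q$ is a reference value for the conductance, and $\xi\ge Q^{1/8}$ is the corresponding length. For integers $n$, let
\[
W_n(x)=\kappa\one_{\{|x|=1\}}+J(x)\one_{\{|x|\le R(n)\}},
\]
and define $W_s$ by linear interpolation. All quantities now refer to the weights $W_s$ and the pinning $h(s)$. A dot denotes $d/ds$ at non-integer $s$.

We compare $K$ with $K_*=(h-g\Delta)^{-1}$, where $-\Delta$ is the lattice Laplacian with symbol $\omega(k)=4-2\cos k_1-2\cos k_2$. We put $\varphi_*=h/(h+g\omega)$, and view $K$ and $K_*$ also as convolution kernels.

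\begin{theo}\label{th:flow}
Let $\kappa$ be large enough, depending on $c_0,C_0,a$. Then $g(0)=\kappa+O(\kappa^{2/3})$. If $Q/2\le g\le2Q$ on $[0,s^*]$, then on this interval
\[
\dot g=\frac14\sum_y\dot W_s(y)|y|^2-\frac1{4\pi}+O(Q^{-1/200}),\qquad\sup_k|\varphi-\varphi_*|\le Q^{-1/5}.
\]
The implicit constants depend only on $c_0,C_0,a$.
\end{theo}

We first prove a priori estimates. Put $\varepsilon=Q^{-1/2}\log Q$, and call $r\in\{1,3,9,\dots\}$ \emph{admissible} if $r\ge\xi Q^{-10}$. The admissible set shrinks as $s$ increases. Call an admissible $r$ \emph{small} if $r-1\le3\xi Q^{-5}$.

\begin{prop}\label{pr:apriori}
Under the hypotheses of Theorem~\ref{th:flow}, $g(0)=\kappa+O(\kappa^{2/3})$, and the following hold on $[0,s^*]$. First,
\begin{equation}\label{eq:H}
v_r\le\varepsilon^2\quad\text{for all admissible }r.
\end{equation}
Second,
\begin{equation}\label{eq:apriori}
\|Y\|_8\le C\xi,\qquad\E|\chi_0|^2\le C\varepsilon\xi^2,\qquad\sup_k|\varphi-\varphi_*|\le Q^{-1/5}.
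\end{equation}
Third, for admissible $r\le\xi$, small $r'$, $2\le p\le8$ and any $\mu$,
\begin{align}
\|hf^\mu_T-h(b_{r'}*K\mu)(Y)\|_p&\le C\varepsilon\|\mu(Y)\|_p,\label{eq:markov}\\
\|f^{b_r}_T-(b_{r'}*Kb_r)(Y)\|_2&\le Q^{-16/15}\quad\text{for every starting point},\label{eq:green}\\
\|b_r*(K-K_*)\|_{\ell^2}^2&\le CQ^{-1/5}\varepsilon^2/h.\label{eq:l2}
\end{align}
\end{prop}

\begin{proof}
We check~\eqref{eq:H} at $s=0$. We then assume it on an initial interval, derive the other bounds there, and improve it to $v_r\le CQ^{-1}\log Q$. By continuity this proves the proposition. Note that~\eqref{eq:H} implies~\eqref{eq:markov} by Proposition~\ref{pr:past}.

\smallskip\emph{Step 1: the initial scale.}
Split the jump rates according to $L=1+(L-1)$. Then $X$ is the Markov walk $X^0$ with rates $W_0$, plus extra jumps that occur at rate at most $2\kappa t$. The number $n$ of extra jumps before $T$ satisfies $En^p\le C_p\kappa/h^2=C_p\kappa^{-1/2}$ for $p\ge1$. Also $|Y-X^0_T|\le Rn$ and $\|X^0_T\|_8\le C\xi$. Hence $\|Y\|_8\le C\xi$, and
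\[
\big|E|Y|^2-E|X_T^0|^2\big|\le C\xi R\|n\|_{8/7}\le C\kappa^{-1/3}\xi^2.
\]
The symbol of $X^0$ is $(\kappa+O(\log\kappa))\omega$. We conclude that at $s=0$
\[
g=\kappa+O(\kappa^{2/3}),\qquad|\varphi-\varphi_*|\le C\kappa^{-1/3}(1-\varphi_*)+C\kappa^{-1/2},
\]
and that $v_r\le K(0,0)\le C\kappa^{-1}\log\kappa+E[T;n\ge1]\le C\kappa^{-1}\log\kappa$.

\smallskip\emph{Step 2: moments.}
Let $m=E|Y|^8$ and $\hat\chi=E[Y'\mid\cF_T]$. Applying~\eqref{eq:markov} to the coordinates and to $|x|^2$ gives
\[
\|\hat\chi\|_8\le C\varepsilon m^{1/8},\qquad\big\|E[|Y'|^2\mid\cF_T]\big\|_4\le C\xi^2+C\varepsilon m^{1/4}.
\]
We use the inequality
\[
|x+y|^8\le|x|^8+|y|^8+8(|x|^6+|y|^6)\,x\cdot y+C(|x|^6|y|^2+|x|^2|y|^6).
\]
By~\eqref{eq:twostep}, the pairs $(Y,Y')$ and $(-Y',-Y)$ have the same law. So~\eqref{eq:hflow} and Proposition~\ref{pr:long} yield
\[
\dot m\le(1+C\varepsilon)m+C\xi^2m^{3/4}+CR^6/h\le2m+C\xi^8.
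\]
Since $\xi^8$ grows at exponential rate at least $4$, we get $m\le C\xi^8$. It follows that $\E|\chi_0|^2=-E[Y\cdot\hat\chi]\le C\varepsilon\xi^2$, and then that $|\dot g|\le C\varepsilon g$.

\smallskip\emph{Step 3: the characteristic function.}
Fix $k$. By~\eqref{eq:hflow}, \eqref{eq:markov} and Proposition~\ref{pr:long},
\[
\dot\varphi=\hat b_{r'}\varphi^2-\varphi+O(\varepsilon),\qquad\dot\varphi_*=(\varphi_*^2-\varphi_*)(1+O(\varepsilon)).
\]
Put $z=1-\varphi_*$ and $u=(\varphi-\varphi_*)/z$. As $s$ increases, we pass through three regimes.

While $z\le Q^{-1/4}$, Taylor's formula and Step~2 give $|u|\le Cz$. So at the first $s\geq0$ with $z\ge Q^{-1/4}$ we have $|u|\le CQ^{-1/4}$. If that $s$ is $0$, this bound comes from Step~1.

From then on, the inequality $|k|\xi\le Q$ holds for a time $O(\log Q)$. During this time $\hat b_{r'}=1+O(\varepsilon)$, so $\dot u=-z(1-u)u+O(\varepsilon/z)$ as long as $|u|\le1$. Since $z$ grows exponentially until it is of order one, $\int\varepsilon z^{-1}ds\le C\varepsilon Q^{1/4}$. Hence $|u|\le\frac12Q^{-1/5}$.

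Once $|k|\xi>Q$, we have $\varphi_*\le CQ^{-2}$. The inequality $\dot\varphi\le\varphi^2-\varphi+C\varepsilon$ then keeps $0\le\varphi\le Q^{-1/5}$. This proves~\eqref{eq:apriori}.

For admissible $r$ we have $K_*(b_r,b_r)\le CQ^{-1}\log Q$. Since $(\varphi-\varphi_*)^2\le Q^{-1/5}(\varphi+\varphi_*)$, Parseval's identity gives~\eqref{eq:l2}.

\smallskip\emph{Step 4: improving~\eqref{eq:H}.}
Let $r\le\xi$ be admissible, and let $A\asymp\varepsilon^{-2/3}$ be a power of $3$. The first part of Proposition~\ref{pr:occ}, with auxiliary side $\max(1,r/A)$, gives $q_r\le C(A^2\varepsilon^4+A^{-4})\le C\varepsilon^{8/3}$. The second part then bounds the left side of~\eqref{eq:green} by $C\varepsilon^{13/6}\le Q^{-16/15}$.

Adding edges decreases $v_r$. If the VRJP starts from the law $b_r$, then $-h\partial_hv_r=Ef^{b_r}_T$. So by~\eqref{eq:green} and~\eqref{eq:l2},
\[
\dot v_r\le h\|b_r*K\|_{\ell^2}^2+Q^{-16/15}\le2h\|K_*\|_{\ell^2}^2+C/Q\le C/Q .
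\]
Each $r$ spends a time $O(\log Q)$ in the window $[\xi Q^{-10},\xi]$. Either it lies there at $s=0$, where Step~1 applies, or it enters from the region $r\ge\xi$, where $v_r\le1/Q$. Thus $v_r\le CQ^{-1}\log Q$.
\end{proof}

\subsection{The weak localization constant}
The bound on $\E|\chi_0|^2$ in~\eqref{eq:apriori} is too large by a factor of about $Q^{1/2}$. We now find its asymptotic value. As in the theory of fluctuations in stochastic homogenization~\cite{DGO}, the idea is to replace the corrector by a functional whose covariances are explicit. Here this functional is linear in the local time.

\begin{proof}[Proof of Theorem~\ref{th:flow}]
Let $\mu(x)=x_1$, and let $\chi^1_x=hF^\mu_x-x_1$ be the first coordinate of $\chi_x$. By~\eqref{eq:hflow} and Propositions~\ref{pr:long} and~\ref{pr:apriori}, it remains to prove
\begin{equation}\label{eq:goal}
h\,\E(\chi^1_0)^2=\frac1{4\pi}+O(Q^{-1/200}).
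\end{equation}
We write $\lesssim$ for an inequality up to a constant times a power of $\log Q$. Put $\delta=\xi/Q$, so that $\xi\delta=1/h$. Let $N_t=E[\mu(Y)\mid\cF_t]$.

Let $r\ge1$ be the least power of $3$ that is at least $\xi Q^{-5}$, and let $b=b_r$. This $r$ is small. Proposition~\ref{pr:occ}, with $r'$ the least admissible side, gives $q_r\le C\varepsilon^4$. Hence $b*K\le C\varepsilon^2$ pointwise, and for any function $w$,
\begin{equation}\label{eq:conv}
\|(b*w)(Y)\|_2\lesssim\xi^{-1}\|w\|_{\ell^2},\qquad\|\ell(b*w)\|_2\lesssim Q^{-1}\|w\|_{\ell^1}.
\end{equation}
Define
\[
\zeta_*(x)=(h-g\Delta)(\mu K_*)(x)=g\big(K_*(x-e_1)-K_*(x+e_1)\big),\qquad\zeta=b*\zeta_*.
\]
The standard gradient estimate for the massive lattice Green function is $|\zeta_*(x)|\le Ce^{-c|x|/\xi}/(1+|x|)$. So $|\zeta|\le C\,b*w$ with $w(x)=e^{-c|x|/\xi}/(r+|x|)$, and
\begin{equation}\label{eq:zeta}
\|\zeta\|_{\ell^2}\lesssim1,\qquad\|\zeta(Y)\|_2\lesssim1/\xi,\qquad\|\ell(|\zeta|)\|_2\lesssim\delta.
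\end{equation}
Consider the processes
\[
A_t=hK^{L_{t\wedge T}}(b,\mu)-\int_0^{t\wedge T}\zeta(X_{t'})\,dt',\qquad U_t=\one_{\{t<T\}}\big(hB^{b\mu}_t-f^\zeta_t\big).
\]
The process $A$ is continuous and of finite variation, with $A_0=0$ by symmetry. By~\eqref{eq:marts}, $A+U$ is a martingale.

\smallskip\emph{Step 1: smoothing the starting point.}
By~\eqref{eq:onesite} and~\eqref{eq:dynkin}, $\E(\chi^1_0)^2=E[\mu(Y)\,hf^\mu(0,L_T)]$. Moreover
\[
K^{L_T}(b,\mu)=(1+\ell(b))f^\mu(0,L_T)+\sum_yb(y)L_T(y)\big(f^\mu(y,L_T)-f^\mu(0,L_T)\big).
\]
By~\eqref{eq:reverse}, $hf^\mu(0,L_T)$ has the law of $hf^\mu_T-\mu(Y)$, whose $L^4$ norm is at most $C\varepsilon\xi$. By~\eqref{eq:reverse} again, the bound~\eqref{eq:jumps} holds with the box centered at $0$ and $f^\mu(0,L_T)$ in place of $f^\mu_T$. H\"older's inequality now gives
\begin{equation}\label{eq:split}
\big|\E(\chi^1_0)^2-E[N_\infty A_\infty]-E[\mu(Y)\ell(\zeta)]\big|\le C\xi^2\big(\varepsilon^3+\sqrt h\,(r-1)\big)\lesssim Q^{-1/2}/h.
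\end{equation}

\smallskip\emph{Step 2: the main term.}
Since $\ell(\zeta)=\E^{L_T}\langle\zeta,\psi-1\rangle$, identities~\eqref{eq:dynkin} and~\eqref{eq:onesite} give
\[
E[\mu(Y)\ell(\zeta)]=h\sum_x\zeta_x\E[F^{\delta_0}_xF^\mu_x]=h\sum_x\zeta_x\E[G(0,x)F_x^\mu]=E[\zeta(Y)f^\mu_T].
\]
By~\eqref{eq:markov} and~\eqref{eq:zeta}, this equals $\langle K,\mu\zeta\rangle$ up to an error $\lesssim Q^{-1/2}/h$. Commuting $\mu$ with the convolution by $b$ turns it into $\langle b*K,\mu\zeta_*\rangle$, at a cost $\lesssim(r-1)\delta$. We have $\|\mu\zeta_*\|_{\ell^2}\le C\xi$ and $\|b*K_*-K_*\|_{\ell^2}\le C(r-1)/Q$. So by~\eqref{eq:l2} we may replace $b*K$ by $K_*$, at a cost $\lesssim Q^{-1/10}/h$. Summation by parts gives
\begin{equation}\label{eq:main}
\langle K_*,\mu\zeta_*\rangle=g\sum_xK_*(x)K_*(x+e_1)=\int\frac{g\cos k_1}{(h+g\omega(k))^2}\,dk=\frac{1+O(1/\xi)}{4\pi h}.
\end{equation}
It remains to show that $E[N_\infty A_\infty]$ is negligible.

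\smallskip\emph{Step 3: the variation of $A$.}
By~\eqref{eq:dK}, $\partial_{\theta_x}K^\theta(b,\mu)=b_xf^\mu(x,\theta)-\Gamma^\theta_x(b,\mu-\mu_x)$. Hence the total variation $|A|$ satisfies
\[
|A|\le\ell(b)\sup_t|N_t|+\Big(h^2\mathcal E_\infty\int_0^T\Gamma_t(b,b)\,dt\Big)^{1/2}+\ell(|\zeta|).
\]
By~\eqref{eq:dK} and~\eqref{eq:marts}, $E\int_0^T\Gamma_t(b,b)dt\le q_r$. Together with~\eqref{eq:garsia} for $p=4$ and~\eqref{eq:zeta}, this gives
\begin{equation}\label{eq:TV}
\||A|\|_{4/3}\lesssim\delta.
\end{equation}

\smallskip\emph{Step 4: $U$ is small.} We claim that
\begin{equation}\label{eq:U}
\Big(h\int_0^\infty E|U_t|^{4/3}dt\Big)^{3/4}=\|hB^{b\mu}_T-f^\zeta_T\|_{4/3}\lesssim Q^{-1/15}\delta.
\end{equation}
Write $hB_T^{b\mu}=\mu(Y)f^b_T+\E^{L_T}[F^b_Y\chi^1_Y]$. As in Step~3, \eqref{eq:dK} and~\eqref{eq:marts} give $E[\one_{\{t<T\}}B^{bb}_t]\le q_r$. This mean is also at most $e^{-ht}(hr^2)^{-2}\le e^{-ht}Q^{18}$. Integrating in $t$ gives $EB^{bb}_T\lesssim Q^{-2}$. By~\eqref{eq:dynkin}, translation invariance and interpolation in~\eqref{eq:apriori},
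\[
E\,\E^{L_T}|\chi_Y|^4=\E[\psi_0|\chi_0|^4]=\E|\chi_0|^4\le C\varepsilon^{2/3}\xi^4.
\]
So the $L^{4/3}$ norm of $\E^{L_T}[F^b_Y\chi^1_Y]$ is $\lesssim Q^{-1/12}\delta$. Next, \eqref{eq:apriori}--\eqref{eq:l2}, \eqref{eq:conv} and~\eqref{eq:zeta} give
\[
\|f^b_T-(b*b*K_*)(Y)\|_2\lesssim Q^{-16/15},\qquad\|f^\zeta_T-(b*K_**\zeta)(Y)\|_2\lesssim Q^{-1/5}\delta.
\]
By the choice of $\zeta$, we have $b*K_**\zeta=b*b*(\mu K_*)$. This differs from $\mu\cdot(b*b*K_*)$ by $\lesssim(r-1)/Q$. The claim follows.

\smallskip\emph{Step 5: $N$ has small oscillations.}
Put $M=Q^{1/30}$ and $k=M^{-1/2}\xi^{-1}e_1$. For $k'\in\{k,2k\}$, let $\rho(x)=e^{ik'\cdot x}$ and
\[
\epsilon^{k'}_t=\one_{\{t<T\}}\big(hf^\rho_t/\varphi(k')-\rho(X_t)\big),\qquad\Sigma(k')=h/\varphi(k')-h=g|k'|^2+O(hQ^{-1/5}).
\]
By~\eqref{eq:marts}, the process $\rho(X_{t\wedge T})+\epsilon_t^{k'}+\Sigma(k')\int_0^{t\wedge T}\rho(X_{t'})dt'$ is a martingale. Set
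\[
\alpha(t)=E\big[|\epsilon^k_t|+|\epsilon_t^{2k}|+|N_t-\mu(X_{t\wedge T})|/\xi\big].
\]
Then $\alpha(0)=0$, and $h\int_0^\infty\alpha\le C\varepsilon$ by~\eqref{eq:markov}.

Let $n=\lceil M\log Q\rceil$, $t_0=0$ and $t_{n+1}=\infty$. For $1\le j\le n$, Markov's inequality and~\eqref{eq:U} provide $t_j\in[\frac{j-1}{Mh},\frac j{Mh}]$ with
\begin{equation}\label{eq:grid}
\alpha(t_j)\le CM\varepsilon,\qquad\|U_{t_j}\|_{4/3}\lesssim M^{3/4}Q^{-1/15}\delta.
\end{equation}
Fix $j<n$, and let $D_t=X_{t\wedge T}-X_{t_j\wedge T}$ for $t\in[t_j,t_{j+1}]$. The martingale above gives
\[
E[1-\cos(k'\cdot D_t)]=g|k'|^2\int_{t_j}^tE[\one_{\{t'<T\}}\cos(k'\cdot D_{t'})]\,dt'+O(Q^{-1/5}+\alpha(t)).
\]
As $g|k|^2(t_{j+1}-t_j)\le CM^{-2}$, the left side is at most $C(M^{-2}+\alpha(t))$. Insert this bound into the same identity at $t=t_{j+1}$, using
\[
(1-\cos x)^2=2(1-\cos x)-\tfrac12(1-\cos2x),\qquad|\cos x-\cos2x|\le3(1-\cos x).
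\]
We obtain $E(1-\cos(k\cdot D_{t_{j+1}}))^2\le CM^{-4}$. By~\eqref{eq:grid}, the same bound holds with $|k|(N_{t_{j+1}}-N_{t_j})$ in place of $k\cdot D_{t_{j+1}}$. Since $x^4\le C(1-\cos x)^2+x^8$ and $\|N_\infty\|_8\le C\xi$, we conclude that
\begin{equation}\label{eq:incr}
E|N_{t_{j+1}}-N_{t_j}|^4\le C\xi^4M^{-2}.
\end{equation}
This also holds for $j=n$, because the event $T>t_n$ has probability $O(1/Q)$. Let $\Omega=\max_j\sup_{t_j\le t\le t_{j+1}}|N_t-N_{t_j}|$. Doob's inequality gives $\|\Omega\|_4\lesssim M^{-1/4}\xi$.

\smallskip\emph{Step 6: conclusion.}
We have $E[N_\infty A_\infty]=E\int_0^\infty N_t\,dA_t$. Replacing $N_t$ by $N_{t_j}$ on $[t_j,t_{j+1})$ costs at most $E[\Omega|A|]$. Since $A+U$ is a martingale and $N_0=U_\infty=0$, what remains is
\[
\sum_{j=0}^nE[N_{t_j}(U_{t_j}-U_{t_{j+1}})]=\sum_{j=1}^nE[(N_{t_j}-N_{t_{j-1}})U_{t_j}].
\]
By~\eqref{eq:TV}, \eqref{eq:grid} and~\eqref{eq:incr},
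\[
|E[N_\infty A_\infty]|\lesssim\big(M^{-1/4}+M^{5/4}Q^{-1/15}\big)\xi\delta\lesssim Q^{-1/120}/h.
\]
Together with~\eqref{eq:split} and~\eqref{eq:main}, this proves~\eqref{eq:goal}.
\end{proof}

\section{Continuous space scaling limits and the phase transition}\label{sec:limit}
We return to the weights~\eqref{eq:model} on $\Z^2$. Their characteristic function $\varphi_h(k)=E\cos(k\cdot X_T)$ is the limit of those on tori. So it inherits the monotonicity in the weights, and the integrated bounds of Proposition~\ref{pr:long} for $\phi=1-\cos(k\cdot x)$.

\subsection{The phase transition for the VRJP}
\begin{theo}\label{th:walk}
Let $X$ be the VRJP with weights~\eqref{eq:model} started at $0$, and let $T$ be an independent exponential time with mean $1/h$.
\begin{enumerate}
\item If $\lambda<\pi^{-2}$, then for every $\kappa\ge0$ there are $c,C>0$ such that, for $h\le1$ and $0<|q|\le1/2$,
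\[
c|q|^2\log\frac1{|q|}\le1-E\cos\big(q\cdot\sqrt h\,X_T\big)\le C|q|^2\log\frac1{|q|}.
\]
Thus $\sqrt h\,X_T$ is tight as $h\to0$, and all its limit points have infinite variance.
\item If $\lambda=\pi^{-2}$, then for every $\kappa\ge0$, $X_T/\sqrt{T\log T}\to0$ in probability as $h\to0$.
\item If $\lambda>\pi^{-2}$, there is $\kappa_0(J)<\infty$ such that for $\kappa\ge\kappa_0(J)$, $X_T/\sqrt{T\log T}$ converges in law, as $h\to0$, to the centered Gaussian with covariance $\frac\pi2(\lambda-\pi^{-2})\mathrm{Id}$.
\end{enumerate}
\end{theo}

\begin{proof}
We have $\log(R(n+1)/R(n))=\frac12+O(1/Q)$ and $R\ge Q^{1/8}$. Therefore
\begin{equation}\label{eq:gain}
\frac14\sum_{R(n)<|y|\le R(n+1)}J(y)|y|^2=\frac{\pi\lambda}4+o(1)\qquad\text{as }Q(n)\to\infty.
\end{equation}

(3) Take $a=\frac{\pi\lambda}4-\frac1{4\pi}>0$ and $\kappa$ large. As long as $Q/2\le g\le2Q$, Theorem~\ref{th:flow} and~\eqref{eq:gain} give $|\dot g-a|\le a/4$, and hence $|g-Q|\le Q/3$. By continuity the hypothesis of Theorem~\ref{th:flow} holds for every $s^*$. Consequently $\dot g\to a$ and $g\sim a\log(1/h)$.

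By Proposition~\ref{pr:long}, restoring all the edges missing from $W_s$ changes $\varphi$ by at most $C/(hR^2)\to0$. Therefore, for $k=q\sqrt{h/\log(1/h)}$ and $w\ge0$,
\[
E\big[e^{-whT}e^{ik\cdot X_T}\big]=\frac{\varphi_{(1+w)h}(k)}{1+w}\longrightarrow\frac1{1+w+a|q|^2}.
\]
So $(hT,\sqrt{h/\log(1/h)}\,X_T)$ converges in law to $(\tau,\sqrt{2a\tau}\,\mathcal N)$, where $\tau$ is a standard exponential variable and $\mathcal N$ is an independent standard Gaussian vector. This proves the claim.

(2) For $\lambda'>0$, the weights are dominated by those of part~(3) with $J+\lambda'|x|^{-4}$ in place of $J$. With $k$ as above, monotonicity gives $\liminf\varphi_h(k)\ge(1+\frac\pi4\lambda'|q|^2)^{-1}$. Let $\lambda'\to0$.

(1) For the upper bound we may increase the weights. Take $\kappa$ large and $a=0$, so that $Q=\kappa$. We construct $J'\ge J$ one shell at a time, so as to hold the conductance near $\kappa$. Put $J'=J$ on $|y|\le R(0)$. On the shell $R(n)<|y|\le R(n+1)$, put
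\[
J'(y)=\begin{cases}J(y)&\text{if }g(n)\ge\kappa,\\ J(y)+|y|^{-4}&\text{if }g(n)<\kappa.\end{cases}
\]
Here $g$ is the flow built from $J'$. This is well defined, since $g(n)$ depends only on the earlier shells.

By Theorem~\ref{th:flow} and~\eqref{eq:gain}, on $(n,n+1)$ we have $-C\le\dot g\le0$ in the first case, because $\lambda<\pi^{-2}$. In the second case $0\le\dot g\le C$. Hence $g=\kappa+O(\kappa^{2/3})$ for all $s$. For the truncated weights this gives $1-\varphi(q\sqrt h)\le C\kappa|q|^2$. Now restore the remaining edges linearly. By Proposition~\ref{pr:long} and Gronwall's lemma,
\[
1-\varphi_h(q\sqrt h)\le C\kappa|q|^2+\frac Ch\sum_{|y|>h^{-1/2}}\frac{1-\cos(\sqrt h\,q\cdot y)}{|y|^4}.
\]
The last term is of order $|q|^2\log(1/|q|)$.

For the lower bound, keep only the edges longer than $h^{-1/2}$. The jump rate at time $t$ is then at most $Ch(1+ht)$. So for each $|y|>h^{-1/2}$, with probability at least $c|y|^{-4}/h$, the only jump before $T$ is a jump to $y$. The same sum therefore bounds $1-\varphi_h(q\sqrt h)$ from below, up to a constant.
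\end{proof}

\subsection{The limiting measure}
Let $(\psi_x)_{x\in\Z^2}=(e^{u_x})_{x\in\Z^2}$ be any limit in law, along growing tori, of the field with weights~\eqref{eq:model} and pinning $h$. The planar analogue of the measures of~\cite{HWZ} is
\[
\mathfrak m_h=h\sum_{x\in\Z^2}e^{u_x}\,\delta_{\sqrt h\,x}.
\]
As in that paper, the total pinning per unit of macroscopic volume is fixed.

\begin{theo}\label{th:measure}
The family $(\mathfrak m_h)_{h\le1}$ is tight in the vague topology, and every limit point $\mathfrak m$ as $h\to0$ has the Lebesgue measure as its mean.
\begin{itemize}
\item If $\lambda<\pi^{-2}$, then for every $\kappa$, $\operatorname{Var}\mathfrak m(\phi)>0$ for every non-zero $\phi\in C_c(\mathbb R^2)$.
\item If $\lambda>\pi^{-2}$ and $\kappa\ge\kappa_0(J)$, then $\mathfrak m_h$ converges in probability to the Lebesgue measure.
\end{itemize}
\end{theo}

\begin{proof}
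By~\eqref{eq:exp}, the mass of a bounded set has exponential moments uniformly in $h$. This gives tightness and convergence of moments. Since $\E\psi_x=1$ and $K$ is the covariance of $\psi$,
\[
\operatorname{Var}\mathfrak m_h(\phi)=h\sum_x\phi(\sqrt h\,x)\,E\phi\big(\sqrt h\,x+\sqrt h\,X_T\big).
\]
In the second case $\sqrt h\,|X_T|\to\infty$ in probability, so the variance tends to $0$. In the first case $\sqrt h\,X_T$ converges in law, along a subsequence, to some $\Xi$. The variance then tends to $(2\pi)^{-2}\int_{\mathbb R^2}|\hat\phi(q)|^2Ee^{iq\cdot\Xi}\,dq$. This is positive, because $Ee^{iq\cdot\Xi}$ is non-negative and positive near $0$, and $\hat\phi$ is analytic.
\end{proof}

\begin{rema}
The pure power law $W_{xy}=\lambda|x-y|^{-4}$ also has a transition. For large $\lambda$ it dominates the weights with $J=|x|^{-4}$ and $\kappa=\lambda-1$. By monotonicity of $K$, its scaling limit is then the Lebesgue measure, whereas its limit points are random for $\lambda<\pi^{-2}$. This change has no counterpart on the critical Dyson lattice, where the limit is random at every temperature~\cite{HWZ}.
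\end{rema}

\begin{rema}
Theorem~\ref{th:walk} identifies $\pi^{-2}$ as the infimum of those $\lambda$ for which some choice of short-range weights is superdiffusive. It does not locate the transition for a fixed small $\kappa$. It concerns the position at an exponential time, whose law is the normalized two-point function of the model, and we do not prove an invariance principle. We also leave open whether the limiting measures for $\lambda<\pi^{-2}$ are unique or singular.
\end{rema}

\end{document}
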